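\documentclass{article}
\newcommand{\C}{{\mathbf C}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\gr}{\mathrm{gr}\,}
\newcommand{\head}[1]{\begin{center}{\bf #1}\end{center}}
\usepackage{amssymb}
\title{Fiber products of Mukai flops and derived categories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\head{Introduction}

Let $H$ be a complex vector space of dimension $h=d_1+\cdots+d_m$, where $m\ge2$ and all $d_i>0$. Let $F$ be the variety of flags in $H$ whose successive quotients have dimensions $d=(d_1,\dots,d_m)$, and let $F^+$ be the flag variety of the reversed type. The cotangent bundles $X=T^*F$ and $X^+=T^*F^+$ resolve the same nilpotent orbit closure. Their scheme-theoretic fiber product $Z$ over it defines
$$\Psi_0:D(X^+)\to D(X),\qquad \bar\Psi_0:K(X^+)\to K(X).$$

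{\bf Problem}. {\em When is $\Psi_0$ an equivalence? When does it at least identify the Grothendieck groups?}

The following cases have been studied.

{\bf Examples}. (1) ([Na 1], [Ka 1]): For a projective space, $\Psi_0$ is an equivalence.

(2) ([Na 2]): Namikawa proved that $\bar\Psi_0$ is an isomorphism for every Grassmannian, and that $\Psi_0$ is not an equivalence for $G(2,4)$. Equivalences with other kernels were then found for $G(2,4)$ in [Ka 2], for all Grassmannians in [CKL], [Ca], and for all $d$ in [CK].

(3) ([Na 2, \S5], [BR]): For complete flags, a composite of Atiyah flops gives an equivalence. Bezrukavnikov and Riche showed that the kernel of a reduced composite is the structure sheaf of a limit of graphs. This limit is a closed subscheme of $Z$.

(4) Stratified Mukai flops come in four types, $A$, $D$, $E_{6,I}$ and $E_{6,II}$ [Na 3]. Fu [Fu, \S6] suggested that the isomorphism in (2) extends to all of them. Fu and Wang [FW] proved its analogue for Chow motives in the first three types.

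We say that $F$ has {\em hook type} if $d=(1,\dots,1,a)$ or $(a,1,\dots,1)$. Projective spaces and complete flag varieties are the two extreme cases. We call $\bar\Psi_0$ an {\em isometry} if it is bijective and $\Psi_0$ preserves the Euler pairing between arbitrary complexes and complexes supported on the zero section.

{\bf Theorem A}. (1) {\em $\bar\Psi_0$ is an isometry if and only if $F$ is a Grassmannian or has hook type.}

(2) {\em $\Psi_0$ is an equivalence if and only if $F$ has hook type.}

{\bf Theorem B}. {\em For the stratified Mukai flops of types $A$, $D$ and $E_{6,I}$, the map $\bar\Psi_0$ is an isomorphism. For type $E_{6,II}$ it is injective, with cokernel of order $159\cdot81^6\cdot231^{20}$.}

So Fu's suggestion is true rationally and false integrally. For the types $d$ excluded in Theorem A (1), we do not decide whether $\bar\Psi_0$ can be bijective without being an isometry.

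The main work is the hook case, treated in the final section. There the deformed fiber product is locally a scheme of pairs of matrices introduced by Knutson [Kn]. He conjectured that it is reduced, and observed that this would make the commuting scheme reduced. We prove that it is normal and Cohen--Macaulay (Theorem (5.1.1)). His degeneration then gives an affirmative answer to a question going back to Artin and Hochster.

{\bf Corollary C}. {\em The scheme of pairs of commuting complex $k\times k$ matrices is reduced, normal and Cohen--Macaulay.}

We do not know whether this corollary has meanwhile been obtained by other means.

Several ideas in \S5 are borrowed. Hodge modules were applied to commuting varieties in [Gi], and to flop kernels in [CDK]. The filtration in (5.6) imitates the costandard filtration of the big tilting sheaf, which corresponds to the structure sheaf of the Steinberg variety ([Be], [DV]). Lemma (5.5) is a K-theoretic form of the recursions and sum rules of [DZ], [KZ].

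\head{\S 1. Dual pairs of flag varieties}

(1.1). Let $G$ be a connected reductive group with maximal torus $T$ and Weyl group $W$. Fix a non-degenerate invariant form on $\mathfrak g$. For $\mu\in\mathfrak t_{\mathbf Q}$, let $\mathfrak p_\mu$ (resp. $\mathfrak n_\mu$) be the sum of the eigenspaces of $\mathrm{ad}\,\mu$ with non-negative (resp. positive) eigenvalue. Let $F$ and $F^+$ be the varieties of conjugates of $\mathfrak p_\mu$ and $\mathfrak p_{-\mu}$. Put
$$\cX=\{(g\mathfrak p_\mu,\xi,\tau);\ \xi\in g(\tau\mu+\mathfrak n_\mu)\},\quad
\cX^+=\{(g\mathfrak p_{-\mu},\xi,\tau);\ \xi\in g(\tau\mu+\mathfrak n_{-\mu})\}.$$
The fibers over $\tau=0$ are $X=T^*F$ and $X^+=T^*F^+$; let $n$ be their dimension. For $\tau\ne0$, both fibers are the adjoint orbit of $\tau\mu$.

Let $\cZ=\cX\times_{\mathfrak g\times\C}\cX^+$, with central fiber $Z$. Let $\Gamma$ be the closure of the part $\tau\neq0$ of $\cZ$. Its central fiber $\Gamma_0$ is a closed subscheme of $Z$.

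The setting of Theorem A is $G=GL(H)$, where $\mu$ has eigenvalues $\mu_1>\cdots>\mu_m$ with multiplicities $d_i$. The stratified Mukai flops are the cases where $G$ is simple and $\mu$ is a fundamental weight with $-\mu\notin W\mu$.

(1.2). The $T$-fixed points of $F$ and $F^+$ are the $\mathfrak p_\nu$ and the $\mathfrak p_{-\nu}$, for $\nu\in W\mu$. Every $G$-orbit in $F\times F^+$ is the orbit $O_\nu$ of some $(\mathfrak p_\mu,\mathfrak p_{-\nu})$. The fiber of $Z$ over this point is
$$N_\nu=\mathfrak n_\mu\cap\mathfrak n_{-\nu}.$$
Up to a sign in the second factor, $Z$ is the zero scheme of the moment map on $T^*(F\times F^+)$. Its components are thus the conormal varieties $Z_\nu$ of the orbits $O_\nu$, and have dimension $n$. The next lemma is in the spirit of the criterion for good Lagrangians in [SKKO].

{\bf Lemma (1.3)}. {\em Let $e\in N_\nu$ satisfy $[\mathfrak p_\mu\cap\mathfrak p_{-\nu},e]=N_\nu$. Then $Z_\nu$ has multiplicity one in the cycle $[Z]$. If moreover some $s\in\mathfrak t$ satisfies $[s,e]=0$ and $(s,\mu-\nu)\ne0$, then $Z_\nu\not\subset\Gamma$.}

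{\em Proof}. The orbit of $z=(\mathfrak p_\mu,\mathfrak p_{-\nu},e)$ has dimension $n$. So the moment map has rank $n$ at $z$, and $\dim T_zZ=n$. This proves the first claim.

A tangent vector to $\cZ$ at $z$ satisfies
$$\dot\tau(\mu-\nu)\in[\mathfrak g,e]+\mathfrak n_\mu+\mathfrak n_{-\nu}.$$
Pairing with $s$ gives $\dot\tau=0$. Hence $\dim T_z\cZ=n<\dim\Gamma$, and $z\notin\Gamma$.

{\bf Lemma (1.4)}. {\em Let $G$ be simply laced, with roots of square length $2$, and let $\mu$ be a weight. Let $\Pi$ be a base of a root subsystem, with $(\gamma,\mu)=1$ for all $\gamma\in\Pi$. Suppose that $\mu-\nu$ is the sum of the positive roots of this subsystem. Then $Z_\nu$ has multiplicity one in both $[Z]$ and $[\Gamma_0]$.}

{\em Proof}. Let $(e,\mu-\nu,f)$ be a principal $\mathfrak{sl}_2$-triple of the subsystem. Let $\mathfrak g^{a,b}$ be the joint eigenspaces of $(\mu,-\nu)$. Then $e\in\mathfrak g^{1,1}$ and $f\in\mathfrak g^{-1,-1}$. By $\mathfrak{sl}_2$-theory, $\mathrm{ad}\,e:\mathfrak g^{a-1,b-1}\to\mathfrak g^{a,b}$ is onto for $a,b\ge1$. So the first claim of (1.3) applies. Moreover
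$$\mathrm{Ad}\exp(-\tau f)\,(e+\tau\nu)=e+\tau\mu .$$
Hence $(\mathfrak p_\mu,\exp(-\tau f)\mathfrak p_{-\nu},e+\tau\mu,\tau)$ is a curve in $\Gamma$ through $z$. Since the orbit of $z$ is dense in $Z_\nu$, we get $Z_\nu\subset\Gamma_0$.

{\bf Proposition (1.5)}. {\em Let $G=GL(H)$. If $F$ is neither a Grassmannian nor of hook type, then $[Z]\ne[\Gamma_0]$.}

{\em Proof}. Give a basis vector the label $(i,j)$ if $\mu$ and $\nu$ act on it by $\mu_i$ and $\mu_j$. Write $v\to v'$ for a matrix unit, where $v,v'$ have labels $(i,j)$, $(i',j')$. It lies in $\mathfrak p_\mu\cap\mathfrak p_{-\nu}$ when $i'\le i$ and $j'\ge j$, and in $N_\nu$ when both inequalities are strict. We define $\nu$ by listing the labels with $i\neq j$. There are two cases.

(i) {\em $d_j\ge2$ for some $1<j<m$.} Take $v,w,w'$ with labels $(j+1,j-1)$, $(j-1,j)$, $(j,j+1)$. There remains a vector $v'$ with label $(j,j)$. Put $e=(v\to v')$. The space $N_\nu$ is spanned by the $v\to y$, where $y$ is $w$, $w'$ or has label $(j,j)$. Each of these equals $[v'\to y,\,e]$.

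(ii) {\em $m\geq3$, $d_1,d_m\ge2$, and the other $d_i$ are $1$.} Take $u_0,v_0$ with label $(m,1)$, and $u_a$ with label $(m-a,a+2)$ for $1\le a\le m-2$. Take $v_1$ with label $(1,2)$ and $w$ with label $(1,m)$. Put
$$e=(v_0\to v_1)+\sum_{a=0}^{m-3}(u_a\to u_{a+1}).$$
The space $N_\nu$ is spanned by the $u_a\to u_b$ with $a<b$, together with
$$v_0\to u_{a+1},\quad u_0\to v_1,\quad v_0\to v_1,\quad u_a\to w,\quad v_0\to w\qquad(0\le a\le m-3).$$
The former lie in $[\mathfrak p_\mu\cap\mathfrak p_{-\nu},e]$, because $e$ is regular nilpotent on the span of the $u_a$. Up to sign, the latter are the brackets of $e$ with
$$v_0\to u_a,\quad u_0\to v_0,\quad v_0\to v_0,\quad u_{a+1}\to w,\quad v_1\to w.$$

In both cases (1.3) applies with $s=(w\to w)$.

\head{\S 2. K-theory}

(2.1). Let $M,M'$ be flag varieties of $G$. Let $z$ be an integral combination of the components of $T^*M\times_{\mathfrak g}T^*M'$. It defines $z_*:H^*_T(T^*M')\to H^*_T(T^*M)$, and such cycles are closed under convolution (cf. [CG]).

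The class of a $T$-invariant Lagrangian cycle restricts, at an isolated fixed point, to an integer multiple of the Euler class of a polarization [MO, \S3.4]. We can therefore define an integer matrix $m_z$ by
$$[z]|_{(x,y)}=m_z(x,y)\,e(T_xM)\,e(T_yM').$$
Suppose that $z$ is the conormal variety of an orbit $O$. Then $m_z(x,y)$ equals $(-1)^{\dim O}$ if $(x,y)\in O$, and $0$ if $(x,y)\notin\bar O$. By the localization formula, $z_*$ has the matrix $(-1)^{\dim M'}m_z$ in the coordinates $\alpha|_x/e(T_xM)$.

For $M=F$ and $M'=F^+$, we index rows and columns by $W\mu$ as in (1.2).

{\bf Lemma (2.2)}. (1) {\em $m_{\Gamma_0}$ is the identity matrix.}

(2) {\em $\det\bar\Psi_0=\pm\det m_Z$, with respect to integral bases.}

(3) {\em If $\bar\Psi_0$ is an isometry, then $[Z]=[\Gamma_0]$.}

{\em Proof}. (1): Each fixed point moves in a fixed line over the $\tau$-line. So the restriction of $[\Gamma]$ can be computed at $\tau\ne0$. There $\Gamma$ is the graph of an isomorphism matching $\nu$ with $\nu$. The tangent space of the adjoint orbit at $\tau\nu$ is $T_\nu F\oplus T_\nu F^+$, and (1) follows.

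(2): For two cycles $z,z'$ on $Z$, the map ${}^tz'_*z_*$ is an endomorphism of degree zero of the free module $H_T^*(X^+)$. So its characteristic polynomial has constant coefficients. This polynomial is thus the same for the matrix ${}^tm_{z'}m_z$ and for the induced map on $H^*(X^+,{\mathbf Z})$.

Taking $z=z'=[\Gamma_0]$ shows that $[\Gamma_0]$ and its transpose act unimodularly on integral cohomology. Taking $z=[Z]$, $z'=[\Gamma_0]$ gives $\det[Z]_*=\pm\det m_Z$. Finally, by Riemann--Roch, $\bar\Psi_0$ is block triangular in the Schubert bases, and its diagonal blocks are those of $[Z]_*$.

(3): The leading term of the Euler pairing is, up to a sign in each degree, the Poincar\'e pairing. So ${}^t[Z]_*[Z]_*$ is the identity on $H^*(X^+)$, and $\mathrm{tr}({}^tm_Zm_Z)=|W\mu|$. Over the open orbit $O_\mu$, the scheme $Z$ is the reduced zero section. Hence the diagonal entries of $m_Z$ are $1$, and the trace forces $m_Z=1$.

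Thus $z=[Z]-[\Gamma_0]$ has $m_z=0$. If $z\ne0$, choose $Z_\nu$ occurring in $z$ with $\dim O_\nu$ maximal. Then $m_z(\mu,\nu)\ne0$, a contradiction.

(2.3). Let $F=G(r,H)$ with $r\le h/2$. Then $\cZ=\Gamma$ by [Na 2, (2.7.1)]. Let $Z^{(j)}$, $0\le j\le r$, be the component of $Z$ on which $\xi$ has generic rank $r-j$. Cautis [Ca, Theorem 4.1] proves that the reflexive sheaf
$${\mathcal T}=\cO_\cZ\Big(\sum_j\frac{j(j+1)}2Z^{(j)}\Big)$$
gives an equivalence between $D(\cX^+)$ and $D(\cX)$, and that its restriction to $\tau=0$ gives one between $D(X^+)$ and $D(X)$.

(2.4). {\em Proof of Theorem A} (1). The condition is necessary by (1.5) and (2.2). For hook type, $\Psi_0$ is an equivalence by (5.7) below. For a Grassmannian, ${\mathcal T}/\cO_\cZ$ is supported on the principal divisor $\tau=0$. Hence its derived restriction to this divisor has class zero. So $\Psi_0$ acts on Grothendieck groups, with or without supports, as Cautis's equivalence does.

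\head{\S 3. Stratified Mukai flops of types $D$ and $E_6$}

We prove Theorem B.

(3.1). In types $A$, $D$ and $E_{6,I}$, each $\mu-\nu$ is a sum of mutually orthogonal roots $\gamma$ with $(\gamma,\mu)=1$. In types $A$ and $D$ these are roots $\epsilon_i-\epsilon_j$, resp. $\epsilon_i+\epsilon_j$, with disjoint indices.

In type $E_{6,I}$, the orbit $W\mu$ is the set of 27 lines on a cubic surface, and two lines are skew exactly when their difference is a root. If $\mu$ and $\nu$ meet, take the roots $\mu-x$ and $x-\nu$, where $x$ is skew to both.

By (1.4), $[Z]=[\Gamma_0]$ in all three types. By (2.2), $\bar\Psi_0$ is an isomorphism.

(3.2). In type $E_{6,II}$ we have $n=50$ and $\mu=a_1+a_2$, where $a_1,a_2$ are skew lines. The orbit $W\mu$ consists of the 216 skew pairs, and the stabilizer of $\mu$ is $S_2\times S_5$.

The roots with $(\alpha,\mu)=1$ are $\alpha_{i,S}$, where $i=1,2$ and $S\subset\{1,\dots,5\}$ has two elements. Those with $(\alpha,\mu)=2$ are $\beta_j=\alpha_{1,S}+\alpha_{2,S'}$, where $S,S',\{j\}$ are disjoint. We have
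$$(\alpha_{i,S},\alpha_{i',S'})=\delta_{ii'}+|S\cap S'|-1.$$
The other 25 lines are
$$l_S=a_i-\alpha_{i,S},\qquad m_{i,j}=a_{3-i}-\beta_j,\qquad n_j=l_{jk}-\beta_k\quad(k\ne j).$$
The line $a_i$ meets exactly the $m_{i,j}$ and the $n_j$. The table lists the ten orbits of $S_2\times S_5$ on $W\mu$. For eight of them it gives a set $\Pi$ as in (1.4).
$$\begin{array}{rlrl}
 &\nu&\mbox{size}&\Pi\\ \hline
1&a_1+a_2&1&\emptyset\\
2&a_1+l_{12}&20&\alpha_{2,12}\\
3&a_1+m_{2,1}&10&\alpha_{2,23},\ \alpha_{2,45}\\
4&l_{12}+l_{13}&30&\alpha_{1,12},\ \alpha_{2,13}\\
5&l_{12}+m_{1,3}&60&\alpha_{2,12},\ \alpha_{1,14},\ \alpha_{1,25}\\
6&l_{12}+n_1&20&\\
7&m_{1,1}+m_{1,2}&20&\\
8&m_{1,1}+m_{2,1}&5&\alpha_{1,23},\ \alpha_{2,45}\\
9&m_{1,1}+n_2&40&\alpha_{1,45},\ \alpha_{2,23},\ \alpha_{1,12}\\
10&n_1+n_2&10&\alpha_{1,13},\ \alpha_{2,24},\ \alpha_{1,25},\ \alpha_{2,15}
\end{array}$$
In rows 8--10 the first two roots span an $A_2$. All other pairs of roots within a row are orthogonal. We number the components $Z_1,\dots,Z_{10}$ by the rows.

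{\bf Lemma (3.3)}. $[Z]=[\Gamma_0]+[Z_6]+[Z_7]$.

{\em Proof}. In row 6, $N_\nu$ is spanned by the eleven root spaces for $\alpha_{i,S}$ with $1\in S$ and for $\beta_3,\beta_4,\beta_5$. Take the orthogonal roots $\gamma_1=\alpha_{1,13}$ and $\gamma_2=\alpha_{2,14}$, and put $e=e_{\gamma_1}+e_{\gamma_2}$.

Both $e_{\gamma_i}$ lie in $[\mathfrak t,e]$. Every other root $\delta$ of $N_\nu$ pairs non-negatively with both $\gamma_i$, and $(\delta,\gamma_i)=1$ for some $i$. Then $e_{\delta-\gamma_i}\in\mathfrak p_\mu\cap\mathfrak p_{-\nu}$ and $[e_{\delta-\gamma_i},e]=\pm e_\delta$.

The orthogonal projection of $\mu-\nu$ to the span of the $\gamma_i$ is $\gamma_1+\gamma_2$, whereas $|\mu-\nu|^2=8$. So (1.3) applies with $s=\mu-\nu-\gamma_1-\gamma_2$.

Interchanging $\mu$ and $\nu$ interchanges rows 6 and 7. The Chevalley involution therefore carries these data to row 7. The other rows are covered by (1.4).

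(3.4). Define $27\times216$ matrices $I,J$ with entries $0,1$. Put $I(x,\nu)=1$ if $x$ is one of the two lines of $\nu$, and $J(x,\nu)=1$ if $x$ meets both. Let $F_0$ be the flag variety whose fixed points are the 27 lines. Up to sign, $I$ and $J$ are the matrices of the conormal bundles of the closed orbits in $F_0\times F$ and $F_0\times F^+$.

The convolution of these two bundles has matrix $\pm{}^tIJ$. It is supported over the orbits in which a line of $\mu$ meets both lines of $\nu$, that is, rows 7, 9 and 10. On its support $(\mathrm{ad}\,\xi)^3=0$, because the parabolic algebras in $F_0$ have abelian nilradical. This excludes $Z_9$ and $Z_{10}$, whose subsystems contain $A_2$.

Hence $m_{Z_7}$ is proportional to ${}^tIJ$. In row 7 the entry of ${}^tIJ$ is $1$, and the orbit has dimension $50-11=39$. So $m_{Z_7}=-{}^tIJ$. By symmetry $m_{Z_6}=-{}^tJI$, and therefore
$$m_Z=1-{}^tIJ-{}^tJI .$$

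Let $L$ and $L'$ be the adjacency matrices for meeting and for skewness on the 27 lines. A line meets ten others, which form five meeting pairs. Two skew lines have five common transversals, which are mutually skew. Thus
$$I\,{}^tJ=8L,\qquad I\,{}^tI=16+L',\qquad J\,{}^tJ=40+10L'.$$
The joint eigenvalues of $(L,L')$ are $(10,16)$, $(-5,4)$, $(1,-2)$, with multiplicities $1,6,20$. Using $\det(1-PQ)=\det(1-QP)$, we get
$$\det m_Z=\det\big((1-8L)^2-(16+L')(40+10L')\big)=-159\cdot81^6\cdot231^{20}.$$
Theorem B now follows from (2.2).

\head{\S 4. Derived categories}

(4.1). Consider two smooth families over a smooth base. Take a kernel on their fiber product which is flat over the base, and whose support is proper over both families. The unit and counit of adjunction are morphisms of kernels, and commute with base change. So the kernel gives an equivalence if and only if it does so on every fiber (cf. [Ka 1, 5.6, 5.7], [Na 2, (4.9)]). Also, a kernel gives an equivalence in one direction if and only if it does in the other. We may therefore reverse $d$ freely.

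{\bf Theorem (4.2)}. {\em If $F=G(r,H)$ with $2\le r\le h/2$, then $\Psi_0$ is not an equivalence.}

{\em Proof}. (i) Choose a subspace $A\subset H$ and a quotient $p:H\to A'$, both of dimension $r-2$. On the open set where $p\xi|_A$ is invertible, we have a $\xi$-stable decomposition
$$H=(A\oplus\xi A)\oplus H',\qquad H'=\ker p\cap\ker p\xi .$$
A subspace $V$ between $\mathrm{Im}\,\xi$ and $\ker\xi$ equals $\xi A\oplus(V\cap H')$. Over this open set, our diagram is thus a locally trivial family of the diagrams for $G(2,H')$. By (4.1) we may assume $r=2$. Again by (4.1), it suffices to show that the functor $\Psi$ with kernel $\cO_\cZ$ is not an equivalence.

(ii) At a point $(V,V^+,\xi,\tau)$ of $\cZ$, add a scalar to $\xi$ so that it kills $V^+$. Then $\xi$ comes from a map $C:H/V^+\to V$. Let $D:V\to H/V^+$ be the natural map. After rescaling $\tau$, the equations of $\cZ$ are $CD=DC=\tau$. They say that $C$ and the adjugate of $D$ are linearly dependent. So $\cZ$ is locally smooth over the cone on $\PP^1\times\PP^3$ (cf. [Na 2, (3.7)]).

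We have $Z^{(2)}=\{C=0\}=F\times F^+$ and $\mathrm{div}(\det C)=Z^{(1)}+2Z^{(2)}$. The latter is the divisor of an exterior product of line bundles. By (2.3), the sheaf $\cO_\cZ(Z^{(2)})$ therefore gives an equivalence $\Phi$. This sheaf is generated locally by $1$ and $\mathrm{adj}(D)/C$. Hence its quotient by $\cO_\cZ$ is a line bundle on $F\times F^+$.

(iii) Let $\C^*$ scale $\xi$ and $\tau$. The equivariant Grothendieck group of $\cX^+$ with support in $F^+$ is $K(F^+)[q^{\pm1}]$. Its Euler form
$$\chi(x,y)=\sum_i(-q)^i\chi(F^+,x^\vee\otimes y\otimes\wedge^iN_{F^+/\cX^+})$$
is sesquilinear and non-degenerate. By (ii), $\Phi^{-1}\Psi$ acts by
$$\phi(x)=x-\chi(b,x)\,a .$$
Here, up to sign, $b$ and $\Phi(a)$ are classes of line bundles on the zero sections. In particular each of $a,b$ is part of a basis.

Suppose that $\Psi$ is an equivalence. Then $\phi$ preserves $\chi$, so $\chi(b,x)=0$ implies $\chi(a,x)=0$. Thus $a=\pm q^jb$ for some $j$. The eigenvalue $1\mp q^j\chi(b,b)$ of $\phi$ on $b$ must be a unit, so $\chi(b,b)$ has at most two terms. But the normal bundle is an extension of $\cO$ by $\Omega^1$, and hence
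$$\chi(b,b)=(1-q)\sum_ib_{2i}(F^+)q^i=1+q^2+\cdots-q^{\dim F+1}.$$
This is a contradiction.

An equivalence induces an isometry. So (1.5), (2.2) and (4.2) prove the necessity in Theorem A (2).

\head{\S 5. Flag varieties of hook type}

(5.1). Let $\mathrm{Mat}$ be the space of $k\times k$ matrices, and let $B$ and $\mathfrak b$ be the upper triangular group and algebra. Regard $M=\{(C,D)\}=\mathrm{Mat}\times\mathrm{Mat}$ as $T^*\mathrm{Mat}$, with base coordinate $D$. Following [Kn], put
$$E=\{(C,D)\in M;\ CD\in\mathfrak b,\ DC\in\mathfrak b\}.$$
Let $t$ and $t'$ be the diagonals of $CD$ and $DC$. Let $w_0\in S_k$ be the longest element, of length $N=k(k-1)/2$.

{\bf Theorem (5.1.1)}. {\em The closed subscheme of $E$ defined by $t'_{k+1-i}=t_i$ $(1\le i\le k)$ is integral, normal and Cohen--Macaulay of dimension $k^2+k$. It is flat over $\C^k$ via $t$.}

(5.2). The locus $t=0$ in $E$ is the union of the conormal bundles of the finitely many $B\times B$-orbits in $\mathrm{Mat}$. It has dimension $k^2$. So $E$ is a complete intersection, flat over $\C^k$.

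Where the $t_i$ are distinct, $CD$ and $DC$ are diagonalized by unique unipotent elements of $B$. Then $C$ and $D$ match up the eigenlines. This part of $E$ is therefore smooth, with one component for each $w\in S_k$, on which $t'_{w(i)}=t_i$. Let $E_w$ be its closure. Then $E$ is reduced with components $E_w$, as shown in [Kn], and $E_1=\mathfrak b\times\mathfrak b$. Let $A_w$ be the normalization of the graded ring $\cO(E_w)$.

{\bf Lemma (5.2.1)}. {\em Let $U\subset\C^k$ be the set where at most one equality $t_i=t_j$ holds. Over $U$, each $E_w$ is normal. If $i<j$ and $w(i)<w(j)$, then over $U$ the divisor $t_i=t_j$ of $E_w$ is reduced and lies in $E_{w\cdot(ij)}$.}

{\em Proof}. Let $k=2$. Then $E_{w_0}$ is defined by the $2\times2$ minors of
$$\left(\begin{array}{ccc}c_{21}&c_{11}&c_{22}\\-d_{21}&d_{22}&d_{11}\end{array}\right),$$
and $t_1-t_2=c_{11}d_{11}-c_{22}d_{22}$ on $E_1$. Both claims follow.

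In general, work where $t_i=t_j$ is the only equality allowed. There is a unique unipotent $u\in B$ with $u_{ij}=0$ such that $u^{-1}CDu$ is diagonal apart from its $(i,j)$ entry. The same holds for $DC$, with the pair $\{w(i),w(j)\}$. After these changes of basis, $C$ and $D$ split into one block of size two and $k-2$ blocks of size one. So $E_w\cup E_{w\cdot(ij)}$ is open in the product of a smooth variety with the scheme for $k=2$. The component with $w(i)<w(j)$ corresponds to $E_1$.

(5.3). Let $GL_k$ act on $M$ by $(Cg^{-1},gD)$. This action fixes $t$. Suppose that $s=(i,i+1)$ and $sw>w$. Put $P=B\cup BsB$ and
$$Y=P\times^B\mathrm{Spec}\,A_w .$$
The variety $Y$ is projective over $M$. It also maps to $P/B=\PP^1$, the space of lines $\ell$ in $Q=\C^{i+1}/\C^{i-1}$.

On $Y$, the matrix $DC$ induces an endomorphism $\eta$ of $Q$ which preserves $\ell$. Let $b$ be its eigenvalue on $Q/\ell$. Then $\sigma=(\eta-b)e_i$ is a section of $\ell=\cO(-1)$. Let $\hat E\subset Y$ be its zero divisor. Where the $t_j$ are distinct, $\hat E$ maps isomorphically onto $E_{sw}$, since $\ell$ must be the eigenline other than $\C e_i$.

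(5.4). We use three facts about mixed Hodge modules. Here $\gr$ refers to the Hodge filtration.

(a) For a non-zero mixed Hodge module on a smooth variety $S$, the graded module is a Cohen--Macaulay sheaf of dimension $\dim S$ on $T^*S$. This is [S 1, 5.1.13], applied to the graded pieces of the weight filtration.

(b) Projective direct images are strict [S 2, 2.14]. For $p:\PP^1\times S\to S$, this gives
$$\gr{\mathcal H}^jp_*\cN={\mathbf R}^jp_*[\gr\cN\to\Omega^1_{\PP^1}\otimes\gr\cN],$$
where the complex is in degrees $-1,0$.

(c) Direct images are compatible with composition and with exterior products. On $\cO_\C(*0)$, the Hodge filtration is $F_j=\cO_\C((j+1)\cdot0)$ for $j\ge0$ [S 2].

For a smooth affine locally closed subvariety $O$, let ${\mathcal M}(O)$ be the direct image of its constant Hodge module. It is concentrated in degree zero. Put $G_w=\gr{\mathcal M}(BwB)$. This is a $B$-equivariant $\cO(M)$-module. Let $\theta$ be the character $\prod_jb_{jj}^{\,j}$ of $B$.

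{\bf Proposition (5.4.1)}. (1) {\em $A_w$ is free over $\C[t]$, and $A_w/(t)\otimes\theta\cong G_w$ equivariantly. In particular $A_w$ is Cohen--Macaulay.}

(2) {\em In (5.3), ${\mathbf R}\Gamma(\hat E,\cO)=A_{sw}$.}

(3) {\em In (5.3), there is a surjection of $\cO(M)$-modules $G_{sw}\to G_w$.}

{\em Proof}. Let $w=1$. By (c), $G_1$ is generated by the symbol of $\prod_id_{ii}^{-1}\prod_{i>j}\delta(d_{ij})$, which has weight $\theta$. Its annihilator is generated by the $c_{ij},d_{ij}$ with $i>j$ and by the $c_{ii}d_{ii}$. This gives (1) for $w=1$.

Assume (1) for $w$, and let $sw>w$. Let $o\in\PP^1$ be the line $\C e_i$. On $P\times^B\mathrm{Mat}=\PP^1\times\mathrm{Mat}$, put
$$\cN={\mathcal M}(P\times^BBwB),\qquad\cN'={\mathcal M}(BsB\times^BBwB).$$
Both subvarieties are affine, because $BwB\cong B\times\C^{\ell(w)}$. Since $sw>w$, the projection $p$ embeds both. Hence $p_*\cN={\mathcal M}(PwB)$ and $p_*\cN'={\mathcal M}(BswB)$, both in degree zero.

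Trivialize $P\to\PP^1$ locally. Then $\cN$ and $\cN'$ become the exterior products of ${\mathcal M}(BwB)$ with $\cO$ and $\cO(*o)$. So $F_j\cN'=\sum_{a\ge0}F_{j-a}\cN((a+1)o)$. It follows that the inclusion
$$[\cN\to\Omega^1(o)\otimes\cN]\subset[\cN'\to\Omega^1\otimes\cN']$$
is a filtered quasi-isomorphism. Indeed, filter the quotient by the order of the pole. On the graded pieces, the differential from order $a\ge1$ to order $a+1$ is multiplication by $-a$, which is a filtered isomorphism. By (b),
$$G_{sw}={\mathbf R}p_*[\gr\cN\to\Omega^1(o)\otimes\gr\cN].\eqno(5.4.2)$$

Let $Y_0\subset Y$ be the subscheme $t=0$. The character $\theta$ induces a line bundle of degree one on $\PP^1$. So (1) for $w$ gives $\gr\cN=\cO_{Y_0}(1)$. The second term of (5.4.2) is then $\cO_{Y_0}\otimes\theta$, where the character is read off at $o$ by the residue.

Since $\cN$ is a $P$-equivariant filtered $D$-module, the moment map of $P$ on $T^*\PP^1\times M$ annihilates $\gr\cN$. Hence the symbol of the differential is $\pm\eta\in\mathrm{Hom}(Q/\ell,\ell)=\Omega^1$. Its image in $\Omega^1(o)=\mathrm{Hom}(\C e_i,\ell)$ is $\pm\sigma$, because $b=0$ on $Y_0$. As $Y$ is flat over $\C^k$, formula (5.4.2) becomes
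$${\mathbf R}\Gamma(\hat E,\cO)\otimes^{\mathbf L}_{\C[t]}\C\cong G_{sw}\otimes\theta^{-1}.$$

By the graded Nakayama lemma, ${\mathbf R}\Gamma(\hat E,\cO)$ is a ring $A$ in degree zero, free over $\C[t]$. It is finite over $\cO(M)$, so (5.3) gives $\cO(E_{sw})\subset A\subset A_{sw}$. These three rings agree over $U$ by (5.2.1). Since $A$ is free and $\C^k\setminus U$ has codimension at least two, $A=A_{sw}$. With (a), this proves (2), and (1) for $sw$.

Finally, the residue at $o$ maps the complex in (5.4.2) onto $G_w$. The kernel is $[\gr\cN\to\Omega^1\otimes\gr\cN]$. By (b), its ${\mathbf R}^1p_*$ is $\gr{\mathcal H}^1p_*\cN=0$. This proves (3).

Give $d_{ij}$ the multidegree $zx_i/y_j$ and $c_{ij}$ the multidegree $zy_i/x_j$, and put $q=z^2$. Let $K_w\in{\mathbf Z}[x^{\pm1},y^{\pm1}][z]$ be the Hilbert series of $A_w$ divided by that of $\cO(M)$. For the complete intersection $E$, the corresponding polynomial is $\Delta(x)\Delta(y)$, where $\Delta(x)=\prod_{i>j}(1-qx_i/x_j)$.

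{\bf Lemma (5.5)}. $\sum_wq^{N-\ell(w)}K_w=\Delta(x)\Delta(y)$.

{\em Proof}. In (5.3), put $r=x_{i+1}/x_i$. At the two fixed points of $\PP^1$, the local coordinate has multidegree $r$ and $r^{-1}$. The local equation $\sigma$ has multidegree $q$ and $qr$ there. By (5.4.1)(2) and localization,
$$K_{sw}=\frac{1-q}{1-r}K_w+\frac{1-qr}{1-r^{-1}}\,s(K_w),$$
where $s$ acts on the $x_j$. Hence
$$K_{sw}+qK_w=(1-qr)\,\frac{K_w-r\,s(K_w)}{1-r},$$
and the last fraction is $s$-invariant.

Let $\Sigma$ be the sum in the lemma. Pairing $w$ with $sw$, we see that $\Sigma/\Delta(x)$ is invariant under each $s$. Its poles can only lie on $qx_i=x_j$ with $i>j$. By symmetry under $w_0$, it has none.

Interchanging $C$ and $D$ sends $E_w$ to $E_{w^{-1}}$ and interchanges $x$ and $y$. So $\Delta(y)$ also divides $\Sigma$.

Now $\deg_zK_1=2N$, and the recursion gives $\deg_zK_w\le2N+2\ell(w)$. Thus $\deg_z\Sigma\le4N$, which is the degree of $\Delta(x)\Delta(y)$. Both polynomials equal $1$ at $z=0$, so they are equal.

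(5.6). {\em Proof of} (5.1.1). Order $S_k$ as $v_1,\dots,v_{k!}=w_0$ by non-decreasing length. Let $I_a\subset\cO(E)$ be the ideal of $\bigcup_{b>a}E_{v_b}$. Then $I_0=0$ and $I_{k!}=\cO(E)$. For $w=v_a$, put
$$\delta_w=\prod_{i<j,\ w(i)<w(j)}(t_i-t_j).$$
It has multidegree $q^{N-\ell(w)}$. For each of its factors, $w\cdot(ij)$ is longer than $w$. By (5.2.1), an element of $I_a$ is therefore divisible by $\delta_w$ on $E_w$ over $U$. Since $A_w$ is free over $\C[t]$, it is divisible in $A_w$. So restriction to $E_w$ gives an injection
$$I_a/I_{a-1}\to\delta_wA_w .$$
By (5.5), the sums over $a$ of the Hilbert series of the two sides agree. Hence all these injections are bijective.

For $w=w_0$ this says that $\cO(E_{w_0})=A_{w_0}$. So $G_{w_0}$ is a cyclic $\cO(M)$-module. By (5.4.1)(3), every $G_w$ is cyclic. By Nakayama's lemma, $A_w=\cO(E_w)$ for every $w$. Thus $I_a/I_{a-1}$ is generated by any element of $I_a$ which restricts to $\pm\delta_w$ on $E_w$.

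Such an element is given by a double Schubert polynomial in $t,t'$, namely the equivariant class of $\overline{BwB}/B$. Indeed, this class vanishes at the fixed points $v\not\le w$, and equals $\pm\delta_w$ at $w$.

Consequently the ideal $I_{k!-1}$ of $E_{w_0}$ is generated by polynomials in $t,t'$. They vanish on the linear space $t'_{k+1-i}=t_i$, so they lie in the ideal of its equations. Hence the scheme in (5.1.1) is $E_{w_0}=\mathrm{Spec}\,A_{w_0}$, and (5.4.1)(1) completes the proof.

{\bf Theorem (5.7)}. {\em If $F$ has hook type, then $Z$ is Cohen--Macaulay and $\Psi_0$ is an equivalence.}

{\em Proof}. (i) We may assume $d=(1,\dots,1,h-k)$. For $0\le j\le k$, let $\cX_j$ be the variety of flags
$$0=V_0\subset\cdots\subset V_j\subset U_j\subset\cdots\subset U_k=H,\qquad\dim V_i=i,\quad\dim U_i=h-k+i,$$
together with $\xi\in\mathrm{End}(H)$ preserving the flag and satisfying $\xi U_j\subset V_j$. The eigenvalues of $\xi$ make $\cX_k$ and $\cX_0$ into $k$-parameter deformations of $X$ and $X^+$.

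On $\cX_k\times_{\mathrm{End}(H)}\cX_0$, the map $\xi$ is the same as a map $C:H/U_0\to V_k$. Let $D:V_k\to H/U_0$ be the natural map. The equations of this fiber product say that $CD$ and $DC$ preserve the flags.

Choose bases of $V_k$ and $H/U_0$ adapted to the flags. The composite of an injection $\C^k\to H$ and a surjection $H\to\C^k$ depends smoothly on the pair, with surjective differential. So the resulting map to $E$ is smooth. Each $E_w$ thus determines a subscheme $\Gamma_w\subset\cX_k\times\cX_0$. We claim that every $\cO_{\Gamma_w}$ gives an equivalence.

(ii) The varieties $\cX_j$ and $\cX_{j-1}$ differ as follows. The endomorphism of $U_j/V_{j-1}$ induced by $\xi$ has rank at most one. One chooses either a line containing its image, or a hyperplane contained in its kernel. This is a locally trivial family of standard flops. Its fiber product is smooth, and gives an equivalence by [BO] and (4.1).

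The iterated fiber product of these $k$ correspondences is defined by $V_j\subset U_j$ and $\xi U_j\subset V_j$ for all $j$. This means $C,D\in\mathfrak b$, so it is $\Gamma_1$. It has the expected dimension $\dim\cX_k$, so no higher Tor occurs. Hence $\cO_{\Gamma_1}$ is the kernel of the composite equivalence.

(iii) Let $s=(i,i+1)$ and $sw>w$. On $\cX_0$, let $b$ be the eigenvalue of $\xi$ on $U_{i+1}/U_i$. On $U_{i+1}/U_{i-1}$, the line $U_i/U_{i-1}$ contains the image of $\xi-b$. Replacing it by a line in the kernel of $\xi-b$ is a family of Atiyah flops from $\cX_0$ to itself.

The fiber product of this flop gives an equivalence. It is the divisor $\sigma=0$ in the $\PP^1$-bundle over $\cX_0$ of choices of the new line. Its pull-back to $\Gamma_w$ is the divisor corresponding to $\hat E$. By (5.6), all $E_v$ are normal. So (5.4.1)(2) and flat base change show that composing $\cO_{\Gamma_w}$ with this flop gives $\cO_{\Gamma_{sw}}$. The claim follows by induction.

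(iv) Number the parameters of $\cX_0$ in the reverse order. By (5.1.1),
$$\Gamma_{w_0}=\cX_k\times_{\mathrm{End}(H)\times\C^k}\cX_0 ,$$
and this scheme is Cohen--Macaulay and flat over $\C^k$. Its central fiber is $Z$. Now apply (4.1).

This completes the proof of Theorem A.

(5.8). {\em Proof of Corollary C}. We use the degeneration of [Kn]. Let $I$ be the ideal generated by the entries of $RS-SR$, where $R,S$ are generic $k\times k$ matrices. Give $r_{ij}$ weight $i$ and $s_{ij}$ weight $-j$. The parts of lowest weight of the generators are
$$(RS)_{ij}\ \ (i<j),\qquad -(SR)_{ij}\ \ (i>j),\qquad(RS)_{ii}-(SR)_{ii}.$$
Put $D=w_0R$ and $C=Sw_0$. Then these polynomials generate the prime ideal $J$ of (5.1.1), which has dimension $k^2+k$.

The initial ideal of $I$ contains $J$. It has the same dimension as $I$, which is at least $k^2+k$ by the simultaneously diagonalizable pairs. So it equals $J$. Since $I$ is homogeneous and its initial ideal defines a normal Cohen--Macaulay variety, so does $I$.

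\end{document}
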